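\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\q}{{\mathfrak q}}

\begin{document}

\title[Mass-critical NLS on surfaces with trapping]
{Large data global well-posedness for the mass-critical Schr\"odinger equation on surfaces with trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic Schr\"odinger equation is globally well-posed in $L^2$ on every negatively curved even asymptotically hyperbolic surface, a class containing all convex cocompact hyperbolic surfaces. The data are arbitrary in the defocusing case and have mass below that of the Euclidean ground state in the focusing case. The curvature may vary and there is no pressure condition. To replace the dispersive estimate, we prove square-summable Strichartz estimates on logarithmic time scales and glue them together using local smoothing. Combined with an escape lemma for concentrated waves, this gives an inverse Strichartz theorem in the presence of trapping.
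\end{abstract}

\maketitle

\section{Introduction}

The goal of this paper is to solve the large data Cauchy problem for the mass-critical Schr\"odinger equation on negatively curved asymptotically hyperbolic surfaces, whatever the size of the trapped set. We also strengthen the lossless Strichartz estimates on these surfaces, and their log-scale counterparts on surfaces of bounded geometry.

Our main result concerns the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta_gu=\mu|u|^2u,\qquad u|_{t=0}=u_0,\qquad \mu=\pm1.
\end{equation}
A solution on an interval $I$ is a function in $C(I;L^2)\cap L^4_{loc}(I;L^4)$ satisfying Duhamel's formula. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ in $\R^2$. Put $m_*=\infty$ if $\mu=1$ and $m_*=\|Q\|_{L^2(\R^2)}$ if $\mu=-1$.

\begin{theorem}\label{main}
Let $(M,g)$ be a negatively curved even asymptotically hyperbolic surface and let $m<m_*$. Then \eqref{nls} has a unique global solution whenever $\|u_0\|_{L^2(M)}\le m$, and for every interval $I$
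\begin{equation}\label{bound}
\int_I\int_M|u|^4\,dx\,dt\le C(M,m)\,(1+|I|).
\end{equation}
If $\mu=-1$, no bound of this form holds for $m=m_*$.
\end{theorem}

The hypotheses are recalled in \S2. They hold for every convex cocompact hyperbolic surface, regardless of the dimension of its limit set. The theorem makes no assertion about scattering.

In $\R^2$, Dodson \cite{D1}, \cite{D2} proved that solutions with $\|u_0\|_2<m_*$ are global and lie in $L^4(\R^{1+2})$, and we shall use this. On hyperbolic space, global solutions in $H^1$ were obtained by Anker and Pierfelice \cite{AP} and Ionescu and Staffilani \cite{IS}, and Ionescu, Pausader and Staffilani \cite{IPS} solved the energy-critical problem on ${\mathbb H}^3$. For the defocusing cubic equation on ${\mathbb H}^2$, Staffilani and Yu \cite{SY} treated radial data in $H^s$, $s>3/4$, and Gavrus \cite{Ga} recently relaxed both assumptions by the $I$-method. At the critical regularity $L^2$, Wilson and Yu \cite{WY} handled radial data for the defocusing mass-critical equation on ${\mathbb H}^3$. All of these works rely on dispersive estimates.

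Less is known when there is trapping. Burq, Guillarmou and Hassell \cite{BGH} proved lossless Strichartz estimates under a pressure condition, and Wang \cite{Wa} proved estimates with an $\e$-loss on all convex cocompact surfaces. Huang, Sogge, Tao and Zhang \cite{HSTZ} obtained lossless estimates for all the surfaces in Theorem~\ref{main}. They deduced local well-posedness of \eqref{nls} in $L^2$, with an existence time that depends on the profile of $u_0$. Their paper is the closest to ours. For the energy-critical wave equation outside weakly trapping obstacles, see Lafontaine and Laurent \cite{LL}. We know of no earlier large data theorem at the $L^2$-critical regularity that allows hyperbolic trapping or general variable curvature.

For large data one must know which linear waves have a large $L^4$ norm. A first step is the following result. Here and below $P=\sqrt{-\Delta_g}$ and $J_j=[j/\la,(j+1)/\la]$.

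\begin{theorem}\label{cube}
Let $(M,g)$ be as in Theorem~\ref{main} and fix $\beta\in C_0^\infty((0,\infty))$. Then for $\la\gg1$
\begin{equation}\label{l3}
\Bigl(\sum_{0\le j\le\la}\bigl\|e^{it\Delta_g}\beta(P/\la)f\bigr\|^3_{L^4(J_j\times M)}\Bigr)^{1/3}\le C\|f\|_{L^2(M)}.
\end{equation}
\end{theorem}

With the exponent $4$ in place of $3$ this is the dyadic $L^4$ estimate of \cite{HSTZ}. The smaller exponent forces a wave whose $L^4$ norm is not small to concentrate on a single interval $J_j$. From there we reach an inverse Strichartz theorem (Proposition~\ref{inv}): such a wave contains a bubble of some width $1/N$ which moves along a geodesic at speed $O(N^2)$. Euclidean theorems of this kind are due to Bourgain \cite{Bo1}, Merle and Vega \cite{MV} and B\'egout and Vargas \cite{BV}. Our selection of the scale is closer to the work of Jao, Killip and Visan \cite{JKV} and Jao \cite{Jao} on quadratic potentials.

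Two further difficulties arise. First, a bubble which has dispersed might be reassembled by interference between the exponentially many geodesics joining two points. We rule this out by showing that, apart from a small fraction of its mass, it occupies boundedly many sheets of the universal cover at each time (Proposition~\ref{ext}). Second, bubbles with speed comparable to $N^2$ feel the curvature along their geodesic. In the limit they solve
\begin{equation}\label{model}
i\partial_sv+\Delta v+k(s)y_2^2\,v=\mu|v|^2v,\qquad (s,y)\in\R\times\R^2,
\end{equation}
to which Dodson's theorems do not apply. So we also need the following.

\begin{theorem}\label{beam}
Suppose that $k$ is bounded together with all its derivatives and that $\inf k>0$. If $\|v(0)\|_{L^2}<m_*$, the solution of \eqref{model} is global and belongs to $L^4(\R^{1+2})$.
\end{theorem}

Theorems \ref{main} and \ref{beam} are proved by induction on the mass, in the tradition of Bourgain \cite{Bo2}, Kenig and Merle \cite{KM} and Tao, Visan and Zhang \cite{TVZ}. The scheme of importing the Euclidean theorem through an extinction estimate comes from \cite{IPS}.

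Theorem~\ref{cube} rests on the key idea of \cite{HSTZ}, which builds on \cite{BGH}, \cite{BS2} and \cite{HS}. A height decomposition and bilinear estimates give a bound on intervals of length $\la^{-1}\log\la$ which is insensitive to trapping, and this gain pays for the logarithmic loss in local smoothing. The log-scale bound that we need is the following one, which also applies to compact surfaces. Bounded geometry means that the injectivity radius is positive and that the curvature $K$ and all its covariant derivatives are bounded.

\begin{theorem}\label{log}
Let $(M,g)$ be a complete surface of bounded geometry with $K\le-\kappa^2<0$, and fix $\beta\in C_0^\infty((0,\infty))$. Then for $\la\gg1$
\begin{equation}\label{l2}
\sum_{0\le j\le\log\la}\bigl\|e^{it\Delta_g}\beta(P/\la)f\bigr\|^2_{L^4(J_j\times M)}\le C\|f\|^2_{L^2(M)}.
\end{equation}
\end{theorem}

In \S2 we prove Theorems \ref{main}--\ref{beam}, assuming Theorem~\ref{log} and three lemmas. The results which only require bounded geometry and negative curvature are proved in \S3, and a local compactness lemma is proved in \S4. We write $A\lesssim B$ for $A\le CB$ and $A\approx B$ for $A\lesssim B\lesssim A$, and we put $\langle s\rangle=1+|s|$.

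\section{Proofs of global results for asymptotically hyperbolic surfaces}

In this section $M$ is the interior of a compact connected surface with nonempty boundary. Near the boundary $g=x^{-2}(dx^2+g_1(x^2))$, where $x$ is a boundary defining function and $g_1$ is a smooth family of metrics on the boundary. We assume that $K<0$. Then $M$ has bounded geometry and $K\le-\kappa^2$ for some $\kappa>0$. The universal cover is denoted by $\pi:\tilde M\to M$. By \cite[Theorem 1.1]{HSTZ},
\begin{equation}\label{str}
\|e^{it\Delta_g}f\|_{L^p_tL^q_x([0,1]\times M)}\lesssim\|f\|_2,\qquad \tfrac1p+\tfrac1q=\tfrac12,\quad 2\le q<\infty.
\end{equation}

Next let $k\ge0$ be smooth and bounded, and let $U_k(s,s')$ be the propagator for the linear part of \eqref{model}. Let $Y_0,Y_1$ solve $Y''=4kY$ with Cauchy data $(0,1)$ and $(1,0)$ at $s=0$. By Mehler's formula (see \cite{Ca}), for $s>0$ the kernel of $U_k(s,0)$ is
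\begin{equation}\label{mehler}
\frac{1}{4\pi i\sqrt{sY_0}}\exp\frac i4\Bigl(\frac{(x_1-y_1)^2}{s}+\frac{Y_0'x_2^2-2x_2y_2+Y_1y_2^2}{Y_0}\Bigr).
\end{equation}
Hence, by Sturm comparison and interpolation,
\begin{equation}\label{disp}
\|U_k(s,s')\|_{L^{4/3}\to L^4}\lesssim|s-s'|^{-1/2}e^{-c|s-s'|},
\end{equation}
where $c\ge0$, and $c>0$ if $\inf k>0$. Since $Y_0\ge s$, $U_k$ also satisfies \eqref{str} on the whole time axis.

For $\zeta=(x,\eta)\in\R^4$ let $W(\zeta)f(y)=e^{i\eta\cdot(y-x/2)}f(y-x)$. We call $\zeta(s)$ a \emph{trajectory} if $\dot x=2\eta$ and $\dot\eta=(0,2kx_2)$. In that case
\[
W(\zeta(s))U_k(s,s')=U_k(s,s')W(\zeta(s')),
\]
and $v\mapsto W(\zeta(s))v$ is a symmetry of \eqref{model}.

The Strichartz estimates and the Christ--Kiselev lemma \cite{CK} give the usual local theory (see \cite{TVZ}). It holds for \eqref{nls} on intervals of length at most one and for \eqref{model} on all intervals. Solutions exist locally, are unique, conserve the $L^2$ norm, and continue as long as their $L^4$ norm is finite. If the linear evolution of the data is small in $L^4$, so is the solution. Finally, we have \emph{stability}. Suppose that $\|\tilde u\|_{L^4}\le A$, that $\tilde u$ solves the equation with an error of size $\e\le\e(A)$ in $L^{4/3}$, and that $\|u(t_0)-\tilde u(t_0)\|_2\le\e$. Then $u$ exists on the same interval and $\|u-\tilde u\|_{L^\infty L^2\cap L^4}\le C(A)\e$.

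\medskip
\noindent{\bf 2.1. Frames and induction on the mass.}

We shall treat two settings at once. In each of them $I_n$ is a sequence of compact intervals.
\begin{itemize}
\item[(I)] The equation is \eqref{nls} and $|I_n|\to0$.
\item[(II)] The $n$-th equation is \eqref{model} with a coefficient $k_n\in\mathcal K$, and the $I_n$ are arbitrary. Here $\mathcal K$ is the closure in $C^\infty_{loc}$ of the translates of a function as in Theorem~\ref{beam}. It is compact.
\end{itemize}
We write $U(t,t')$ for the $n$-th linear propagator and $U^*F=\int U(0,t)F(t)\,dt$. We pass to subsequences without changing notation.

In setting (I), a \emph{frame} consists of times $t_n\in I_n$, unit speed geodesics $\gamma_n$, and numbers $N_n\to\infty$ and $0\le\xi_n\lesssim N_n^2$. Let $(x_1,x_2)$ be Fermi coordinates along $\gamma_n$. Dropping the index on $N$ and $\xi$, we put
\[
u^\flat(s,y)=N^{-1}e^{-i(\xi x_1-\xi^2t)}u(t_n+t,x),\qquad t=\frac s{N^2},\quad x=\Bigl(2\xi t+\frac{y_1}N,\frac{y_2}N\Bigr),
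\]
for $|y|\le N^{1/2}$, and $u^\flat=0$ otherwise. The reverse operation, again with extension by zero, is denoted by $v\mapsto v^\sharp$. For functions of the space variable alone we take $s=0$. On $|y|\le N^{1/2}$ these maps preserve the $L^2_y$ and $L^4_{s,y}$ norms up to a factor $1+o(1)$.

We have $g=G^2dx_1^2+dx_2^2$ with $G=1-\frac12K(\gamma_n(x_1))x_2^2+O(|x_2|^3)$. In the frame, $N^{-2}(i\partial_t+\Delta_g)$ becomes $i\partial_s+H_n$, where
\[
H_n=G^{-2}\partial_{y_1}^2+\partial_{y_2}^2+(1-G^{-2})\Bigl(\frac{\xi^2}{N^2}-\frac{2i\xi}N\partial_{y_1}\Bigr)
-\frac{G_{x_1}}{G^3}\Bigl(\frac{i\xi}{N^2}+\frac{\partial_{y_1}}N\Bigr)+\frac{G_{x_2}}{NG}\partial_{y_2}.
\]
Along a subsequence $\xi_n/N_n^2\to\alpha\ge0$, and, with convergence of the coefficients in $C^\infty_{loc}$,
\begin{equation}\label{conv}
H_n\to\Delta+k(s)y_2^2,\qquad k(s)=-\alpha^2\lim K(\gamma_n(2\alpha s)).
\end{equation}
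So either $k=0$ or $k$ is as in Theorem~\ref{beam}. We include in the definition of a frame that these limits exist and that $\xi_n/N_n$ converges in $[0,\infty]$.

In setting (II), a frame consists of times $t_n\in I_n$, trajectories $z_n$, and scales with $N_n\equiv1$ or $N_n\to\infty$. We put $u^\flat(s,y)=N^{-1}[W(-z_n(t))u(t)](y/N)$, where $t=t_n+s/N^2$. The convergence in \eqref{conv} now holds with $k=\lim N_n^{-4}k_n(t_n+s/N_n^2)$, which belongs to $\mathcal K$ or vanishes.

In both settings we call \eqref{model} with this $k$ the \emph{limit equation}. In the next two lemmas $\mu=0$ is allowed.

\begin{lemma}\label{approx}
Let $v$ solve the limit equation on a compact interval $J\ni0$. For large $n$ the solution $v_n$ with $v_n(t_n)=v(0)^\sharp$ exists on $t_n+N_n^{-2}J$, and there $v_n-v^\sharp\to0$ in $L^\infty L^2\cap L^4$.
\end{lemma}

\begin{proof}
Approximate $v(0)$ in $L^2$ and $\mu|v|^2v$ in $L^{4/3}$ by test functions, and solve the inhomogeneous linear equation. The solution is a Schwartz function of $y$. Cutting it off, we get a smooth $\tilde v$ with compact support in $y$ which is arbitrarily close to $v$ in $L^\infty L^2\cap L^4$ and solves the limit equation with an arbitrarily small error in $L^{4/3}$. By \eqref{conv}, we can apply stability to $\tilde v^\sharp$.
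\end{proof}

\begin{lemma}\label{weak}
Let $u_n$ be solutions on $I_n$ which are bounded in $L^\infty L^2\cap L^4$, extended by zero outside $I_n$. If $u_n^\flat(0)\rightharpoonup0$ in $L^2$, then $u_n^\flat\to0$ in $L^q_{loc}(\R^{1+2})$ for every $q<4$.
\end{lemma}

This is proved in \S4. The next two propositions are the main linear results, and we postpone their proofs to the end of this section.

\begin{proposition}\label{ext}
For every frame and every $\phi\in L^2(\R^2)$,
\[
\lim_{S\to\infty}\limsup_{n\to\infty}\|U(t,t_n)\phi^\sharp\|_{L^4(\{t\in I_n:\,|t-t_n|\ge S/N_n^2\})}=0.
\]
\end{proposition}

Let $F_n$ be bounded in $L^{4/3}$ and vanish for $t\notin I_n$. We call the sequence \emph{diffuse} if $\langle F_n,\varphi^\sharp\rangle\to0$ for every $\varphi\in L^4(\R^{1+2})$ and every frame defined along a subsequence.

\begin{proposition}\label{inv}
If $F_n$ is diffuse, then $\|U^*F_n\|_2\to0$.
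\end{proposition}

Proposition~\ref{ext} lets us extend Lemma~\ref{approx} to long times. Suppose that $v$ solves the limit equation on $[0,\infty)$ with finite $L^4$ norm. Then $v(S)-U_k(S,0)\phi_+\to0$ in $L^2$ for some $\phi_+$. By the linear and nonlinear cases of Lemma~\ref{approx}, $v_n(t)$ is close in $L^2$ to $U(t,t_n)\phi_+^\sharp$ at $t=t_n+S/N_n^2$, if $S$ and then $n$ are large. Its linear evolution from that time on is therefore small in $L^4(I_n)$. Hence $v_n$ exists on $I_n\cap[t_n,\infty)$ and
\begin{equation}\label{prof}
\|v_n-v^\sharp\|_{L^4(I_n\cap[t_n,\infty))}\to0.
\end{equation}
The same holds backward in time.

Call $m$ \emph{good} if every sequence of solutions with $\limsup\|u_n\|_2\le m$, on any intervals $I_n$ allowed in the setting, is bounded in $L^4(I_n)$. In that case solutions with such data exist on all of $I_n$ for large $n$. Small $m$ are good. Let $m_c$ be the supremum of the good numbers. If $m_c<m_*$, a diagonal argument gives a \emph{critical sequence}, that is, solutions with $\|u_n\|_2\to m_c$ and $\|u_n\|_{L^4(I_n)}\to\infty$.

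\begin{lemma}\label{crit}
Assume that in each frame with $N_n\to\infty$ the solutions of the limit equation with $\|v\|_2<m_*$ are global and lie in $L^4$. Suppose that $m_c<m_*$, that $u_n$ is a critical sequence, and that $I_n'\subset I_n$ are intervals with $\|u_n\|_{L^4(I_n')}=\eta_0$, a small constant. Then along a subsequence there is a frame with $t_n\in I_n'$ and $N_n\equiv1$ in which $u_n^\flat(0)$ converges strongly in $L^2$.
\end{lemma}

\begin{proof}
Let $F_n=\one_{I_n'}|u_n|^2u_n$. On $I_n'$, $u_n$ differs from a linear solution by $O(\eta_0^3)$ in $L^4$. Thus
\[
\eta_0^4=\langle F_n,u_n\rangle\le\|U^*F_n\|_2\|u_n\|_2+C\eta_0^6 .
\]
By Proposition~\ref{inv}, $F_n$ is not diffuse. By Lemma~\ref{weak}, applied on $I'_n$ with $q=3$, there is a frame with $t_n\in I_n'$ in which $u_n^\flat(0)\rightharpoonup\phi\ne0$. If $N_n\equiv1$ and $\|\phi\|_2=m_c$, we are done.

Otherwise the solution $v$ of the limit equation with data $\phi$ is global and lies in $L^4$, by hypothesis or by the definition of $m_c$. Let $v_n$ be as in \eqref{prof}, and let $w_n$ be the solution with $w_n(t_n)=u_n(t_n)-\phi^\sharp$. Since $\|w_n\|_2^2\to m_c^2-\|\phi\|_2^2$, the $w_n$ exist on $I_n$ and are bounded in $L^4(I_n)$. By Lemma~\ref{weak}, $w_n^\flat\to0$ in $L^3_{loc}$. Approximating $v$ in $L^4$ by test functions and using \eqref{prof}, we find that
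\[
\bigl\||v_n|^2|w_n|+|v_n||w_n|^2\bigr\|_{L^{4/3}(I_n)}\to0.
\]
So we can apply stability to $v_n+w_n$. It shows that $u_n$ is bounded in $L^4(I_n)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In setting (I), the first hypothesis of Lemma~\ref{crit} holds by Dodson's theorems and Theorem~\ref{beam}. There are no frames with $N_n\equiv1$ in this setting, and so $m_c\ge m_*$. Therefore, given $m<m_*$, there are $\tau,C>0$ such that every solution with $\|u\|_2\le m$ on an interval of length at most $\tau$ has $L^4$ norm at most $C$. Conservation of mass now gives global existence and \eqref{bound}.

If $\mu=-1$, apply Lemma~\ref{approx} to $e^{is}Q$ on $[0,S]$, in a frame with $\xi_n=0$. By stability we may normalize the data to have norm exactly $m_*$. The $L^4$ norms on $[0,S/N_n^2]$ tend to $S^{1/4}\|Q\|_4$, and $S$ is arbitrary.
\end{proof}

\noindent{\bf 2.2. The limit equation.}

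We now prove Theorem~\ref{beam}. In setting (II), Dodson's theorems give the first hypothesis of Lemma~\ref{crit}. We assume that $m_c<m_*$ and derive a contradiction in three steps.

\smallskip
\emph{Step 1. A compact solution.} Take a critical sequence and choose $I_n'$ so that the $L^4$ norms on both sides of it tend to infinity. Let $v$ be the maximal solution of the limit equation whose data are the strong limit in Lemma~\ref{crit}. Then $\|v\|_2=m_c$. By \eqref{prof} and stability, $v$ has infinite $L^4$ norm in both time directions.

Divide its lifespan into consecutive intervals $I^j$, $j\in\Z$, with $\|v\|_{L^4(I^j)}=\eta_0$. Given any sequence $j_n$, we can repeat the preceding argument for $v$ itself, with $I_n'=I^{j_n}$. The new limit solution has $L^4$ norm $2\eta_0$ on each side of $0$ in some compact interval. By Lemma~\ref{approx} and stability, $v^\flat$ converges on that interval in $L^\infty L^2\cap L^4$. In particular the interval contains $I^{j_n}-t_n$ for large $n$. It follows that $|I^j|\approx1$, so that $v$ is global, and that the orbit of $v$ is precompact modulo the operators $W(\zeta)$.

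Choose $z(\sigma)$ to maximize $|\langle v(\sigma),W(z)e^{-|y|^2}\rangle|$. Then $\{W(-z(\sigma))v(\sigma)\}$ is precompact, because $W(\zeta)\rightharpoonup0$ as $\zeta\to\infty$. Let $z_\sigma$ be the trajectory with $z_\sigma(\sigma)=z(\sigma)$, and put
\[
v^\sigma(s)=W(-z_\sigma(\sigma+s))\,v(\sigma+s).
\]
These functions solve \eqref{model} with translated coefficients and are bounded in $L^4([-1,1]\times\R^2)$. By Lemma~\ref{approx} and stability they form a precompact family in $L^\infty L^2\cap L^4$ on $[-1,1]$. This implies that $|z_\sigma(\sigma')-z(\sigma')|\lesssim1$ for $|\sigma-\sigma'|\le1$.

Since $k\approx1$, the equation $w'+w^2=4k$ has global solutions $w_+\approx1$ and $w_-\approx-1$. In the $(x_2,\eta_2)$-plane the lines spanned by $(1,w_\pm(s)/2)$ are invariant under the flow and uniformly transverse. The first is expanded and the second contracted, at an exponential rate. Summing the resulting geometric series, we find a trajectory in this plane which stays within bounded distance of the corresponding components of $z(\sigma)$. After applying the associated symmetry, we may assume that $z(\sigma)$ lies in the $(x_1,\eta_1)$-plane. The flow in that plane is free, so
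\begin{equation}\label{drift}
|z_\sigma(\sigma')-z(\sigma')|\lesssim\langle\sigma-\sigma'\rangle^2 .
\end{equation}

By precompactness, \eqref{disp} and the density of $L^{4/3}\cap L^2$ in $L^2$, $U_k(s,T)v(T)\rightharpoonup0$ as $T\to\pm\infty$. So for each $v^\sigma$, with $F=|v^\sigma|^2v^\sigma$, we have as weak limits
\begin{equation}\label{duh}
v^\sigma(s)=i\mu\int_s^{\infty}U(s,s')F(s')\,ds'=-i\mu\int_{-\infty}^sU(s,s')F(s')\,ds'.
\end{equation}

\smallskip
\emph{Step 2. Regularity and decay.} For a trajectory $\zeta$ let $\delta_\zeta=W(\zeta(s))-1$. This operation commutes with the integrals in \eqref{duh}. Call $\zeta$ \emph{tempered} if its $(x_2,\eta_2)$-component lies in the contracted line. Then $|\zeta(s)|\lesssim\langle s\rangle|\zeta(0)|$ for $s\ge0$. For a small $\tau>0$, let $E_j=[j\tau,(j+1)\tau]\times\R^2$ and
\[
\omega(r)=\sup\|\delta_\zeta F\|_{L^{4/3}(E_0)},
\]
the supremum being over all $\sigma$ and all tempered $\zeta$ with $|\zeta(0)|\le r$. This is finite, and $\omega(\ell r)\le\ell\omega(r)$ for $\ell\in{\mathbb N}$. We claim that
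\begin{equation}\label{lip}
\omega(r)\lesssim r .
\end{equation}

Let $r\le1$. On $E_j$, $v^\sigma$ is obtained from $v^{\sigma+j\tau}|_{E_0}$ by a time shift, a constant phase and an operator $W(\tilde z(s))$. Here $|\tilde z|\lesssim\langle j\tau\rangle^2$ by \eqref{drift}. The operators $W(\zeta)$ and $W(\tilde z)$ commute up to a constant factor $1+O(|\zeta||\tilde z|)$. So, with a constant independent of $\tau$,
\begin{equation}\label{shift}
\|\delta_\zeta F\|_{L^{4/3}(E_j)}\le C\langle j\tau\rangle^3(\omega(r)+r),\qquad j\ge0.
\end{equation}
In the first integral in \eqref{duh}, use the Strichartz estimate for $j=0,1$ and \eqref{disp} for $j\ge2$. This gives
\begin{equation}\label{crude}
\|\delta_\zeta v^\sigma\|_{L^4(E_0)}\le C_\tau(\omega(r)+r).
\end{equation}

Next, $|\delta_\zeta F|\lesssim(|v^\sigma|^2+|W(\zeta)v^\sigma|^2)|\delta_\zeta v^\sigma|$. By precompactness in $L^4$, there are $\eta_\tau\to0$ as $\tau\to0$ and $\e_R\to0$ as $R\to\infty$ such that
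\begin{equation}\label{split}
\|\delta_\zeta F\|_{L^{4/3}(E_0)}\le\eta_\tau\|\delta_\zeta v^\sigma\|_{L^4(E_0\cap\{|y|\le R\})}+\e_R\|\delta_\zeta v^\sigma\|_{L^4(E_0)}.
\end{equation}
Let $\chi$ be a smooth cutoff to $|y|\le2R$ which equals one for $|y|\le R$. In the same way, using \eqref{crude},
\begin{equation}\label{out}
\|\delta_\zeta((1-\chi)F)\|_{L^{4/3}(E_0)}\le C_\tau\e_R\,\omega(r)+C_\tau r .
\end{equation}

We can now improve \eqref{crude} on $|y|\le R$. For $j\ge2$ write $F=\chi_jF+(1-\chi_j)F$ on $E_j$, where $\chi_j$ is $\chi$ translated by the spatial part of $\tilde z$. The argument for \eqref{shift} transfers \eqref{out} to $E_j$ at the cost of a factor $\langle j\tau\rangle^3$, which is absorbed by the decay in \eqref{disp}. By \eqref{mehler}, the contribution of $\chi_jF$ to \eqref{duh} and its gradient are bounded on $E_0\cap\{|y|\le 2R\}$ by $C_{\tau,R}\langle j\rangle^2e^{-cj\tau}$. So applying $\delta_\zeta$ to it gains a factor $r$. Altogether,
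\[
\|\delta_\zeta v^\sigma\|_{L^4(E_0\cap\{|y|\le R\})}\le(C+C_\tau\e_R)\,\omega(r)+C_{\tau,R}\,r .
\]
With \eqref{split} and \eqref{crude} this yields $\omega(r)\le(C\eta_\tau+C_\tau\e_R)\omega(r)+C_{\tau,R}r$. Taking $\tau$ small and then $R$ large proves \eqref{lip}. Its time-reversed version holds as well.

We deduce that
\begin{equation}\label{lip2}
\|\delta_\zeta v^\sigma(0)\|_2\lesssim|\zeta(0)|
\end{equation}
for three families of trajectories. If $\zeta$ lies in the contracted line, then $W(\zeta)$ commutes with $W(\tilde z)$. By \eqref{duh} and \eqref{lip}, the left side of \eqref{lip2} is $\lesssim\sum_{j\ge0}|\zeta(j\tau)|\lesssim|\zeta(0)|$. The expanded line is handled by the second integral in \eqref{duh}. If $\zeta$ lies in the $(x_1,\eta_1)$-plane, we pair the two integrals with each other, as in \cite{CKSTT}. By \eqref{disp} and \eqref{shift},
\[
\|\delta_\zeta v^\sigma(0)\|_2^2\lesssim|\zeta(0)|^2\sum_{j,j'\ge0}\langle j\rangle^3\langle j'\rangle^3e^{-c\tau(j+j')}\lesssim|\zeta(0)|^2 .
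\]
The three families span $\R^4$. Letting $\zeta\to0$, we see that $yv^\sigma(0)$ and $\nabla v^\sigma(0)$ are bounded in $L^2$, uniformly in $\sigma$.

\smallskip
\emph{Step 3. The virial identity.} By persistence of regularity, $yv$ and $\nabla v$ belong to $C(\R;L^2)$. The mean position and momentum of $v$ form a trajectory, which we remove by a symmetry. By Step 2, $V(s)=\|yv(s)\|_2^2$ is then bounded. On the other hand,
\[
V''=8\|\nabla v\|_2^2+4\mu\|v\|_4^4+8k\|y_2v\|_2^2\ge c\bigl(\|\nabla v\|_2^2+\|y_2v\|_2^2\bigr)\ge c\,m_c^2 .
\]
For $\mu=-1$ we used $m_c<\|Q\|_2$ and Weinstein's inequality \cite{We}, $\|v\|_4^4\le2\|Q\|_2^{-2}\|v\|_2^2\|\nabla v\|_2^2$. This contradiction proves Theorem~\ref{beam}. \qed

\medskip
\noindent{\bf 2.3. Improved lossless Strichartz estimates.}

To prove Theorem~\ref{cube} we shall use Theorem~\ref{log} and three known facts, valid for $\beta\in C_0^\infty((0,\infty))$ and $\la\gg1$.

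\smallskip
\noindent(a) \emph{Local smoothing} (\cite[\S2.1]{HSTZ}, based on \cite{BD} and \cite{Ta}). For $\chi\in C_0^\infty(M)$,
\begin{equation}\label{ls}
\|\chi e^{it\Delta_g}\beta(P/\la)f\|_{L^2([0,2]\times M)}\lesssim\la^{-1/2}(\log\la)^{1/2}\|f\|_2 .
\end{equation}
The logarithm can be omitted if $\operatorname{supp}\chi$ misses the union of the trapped geodesics, which is compact.

\smallskip
\noindent(b) \emph{A background surface} (\cite[\S2]{HSTZ}). Outside a compact set, $M$ agrees with a finite disjoint union $M_0$ of simply connected, negatively curved, asymptotically hyperbolic surfaces. On $M_0$, \eqref{ls} holds without the logarithm. By Chen and Hassell \cite{CH}, on each component the spectral measure of $(-\Delta-\frac14)_+^{1/2}$ at $\nu\gg1$ has kernel
\[
\sum_\pm\nu e^{\pm i\nu d}b_\pm+O(\nu^{-\infty}),\qquad
|\partial_\nu^\ell b_\pm|\lesssim\nu^{-\ell}(1+\nu\min(d,1))^{-1/2}e^{-d/2},
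\]
where $d=d(x,y)$.

\smallskip
\noindent(c) \emph{Frequency cutoffs} (\cite[\S2.1, \S4]{HSTZ}). We have $\beta(P/\la)=B_\la(P)+C_\la(P)$, where $C_\la(\tau)=O((\la+|\tau|)^{-\infty})$ and the kernel of $B_\la(P)$ is supported in a small fixed neighborhood of the diagonal. For $1<q<\infty$,
\begin{equation}\label{lp}
\Bigl\|\Bigl(\sum_{\la\in2^{\mathbb N}}|B_\la(P)f|^2\Bigr)^{1/2}\Bigr\|_q\lesssim\|f\|_q .
\end{equation}
If $\tilde\beta=1$ near $\operatorname{supp}\beta$ and $\chi\in C_0^\infty$, then $(1-\tilde\beta(P/\la))\chi\beta(P/\la)$ is $O(\la^{-\infty})$ from $L^2$ to every Sobolev space.

\begin{proof}[Proof of Theorem~\ref{cube}]
If $I$ is a union of consecutive intervals $J_j$, let $\|\cdot\|_{Z(I)}$ be the $\ell^3L^4$ norm in \eqref{l3} restricted to $I$. Suppose that $e^{it\Delta}\tilde\beta(P/\la)$ is bounded from $L^2$ to $Z(I)$, and that \eqref{ls} holds for a cutoff $\chi_1$ without the logarithm. If $(i\partial_t+\Delta)w=F=\chi_1F$ and $t_0\in I$, then
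\begin{equation}\label{glue}
\|\tilde\beta(P/\la)w\|_{Z(I)}\lesssim\|w(t_0)\|_2+\la^{-1/2}\|F\|_{L^2_{t,x}(I)} .
\end{equation}
Indeed, by the dual of \eqref{ls}, the untruncated Duhamel operator maps $\ell^2L^2(J_j)$ to $\ell^3L^4(J_j)$ with norm $O(\la^{-1/2})$. The discrete Christ--Kiselev lemma handles the source terms in intervals other than the one containing $t$. The remaining term is controlled by $\|F\|_{L^1(J_j;L^2)}\le\la^{-1/2}\|F\|_{L^2_{t,x}(J_j)}$.

Let $u=e^{it\Delta_g}\beta(P/\la)f$ with $\|f\|_2=1$. Take $\chi\in C_0^\infty(M)$ equal to one on a large compact set and put $F=[\Delta_g,\chi]u$. Let $\chi_1\in C_0^\infty$ equal one near $\operatorname{supp}\nabla\chi$ and be supported away from the trapped geodesics, in the region where $M$ and $M_0$ agree. By ellipticity, $\|F\|_2\lesssim\la\|\chi_1u\|_2+\la^{-1}\|\chi_1\Delta_gu\|_2$. So (a) gives $\|F\|_{L^2_{t,x}}\lesssim\la^{1/2}$.

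Group the $J_j$ into intervals $I$ of length $\approx\la^{-1}\log\la$. By Theorem~\ref{log} and (c), we may apply \eqref{glue} to $\chi u$ on each $I$. Square, average over $t_0\in I$ and sum. Since $\ell^2\subset\ell^3$, we obtain
\[
\|\chi u\|_Z^2\lesssim\frac{\la}{\log\la}\|\chi u\|_{L^2_{t,x}}^2+\la^{-1}\|F\|^2_{L^2_{t,x}}+\la^{-1}\lesssim1 .
\]

The function $(1-\chi)u$ solves the equation on $M_0$ with source $-F$. By (c) it is also localized to frequencies $\approx\la$ for the Laplacian of $M_0$, up to $O(\la^{-\infty})$. By (b), the kernel of $e^{it\Delta}\tilde\beta^2(P/\la)$ on $M_0$ is $O(\la(\la|t|)^{-10})$ for $\la^{-1}\le|t|\le2$. To see this, use van der Corput's lemma when $d\approx\la|t|$ and integrate by parts otherwise. So the $TT^*$ operator maps $L^{4/3}(J_{j'}\times M_0)$ to $L^4(J_j\times M_0)$ with norm $O(\langle j-j'\rangle^{-5})$, the case $|j-j'|\le1$ being the usual Strichartz estimate. By Schur's test, \eqref{glue} applies on $M_0$ on the whole time interval. It gives $\|(1-\chi)u\|_Z\lesssim1$.
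\end{proof}

\noindent{\bf 2.4. Extinction of concentrated waves.}

Fix $o\in\tilde M$ and write the metric in polar coordinates about $o$ as $d\rho^2+\J^2d\theta^2$. Let $X=\exp_o^{-1}:\tilde M\to\R^2$ and $\Theta=\J/\rho\ge1$. The following bounds are proved in \S3.3.

\begin{lemma}\label{polar}
We have $\partial_\rho\log\J\ge\kappa$. The first and second covariant derivatives of $X$ and $\log\Theta$ are bounded on $\tilde M$, uniformly in $o$.
\end{lemma}

In particular $|\nabla\log\J|\lesssim1$ and $|\partial_\theta(1/\J)|\lesssim1$ for $\rho\ge1$. For an arc $\A$ of directions at $o$, let $\rho_\A$ be the least $\rho\ge1$ with $|\A|\max_\A\J(\rho,\cdot)\ge1$. It follows that
\begin{equation}\label{arc}
\J(\rho_\A,\theta)\approx1/|\A|\quad\text{for }\theta\in\A,\qquad\rho_\A\lesssim1+\log(2\pi/|\A|).
\end{equation}
The next lemma is where we use the fact that $M$ has ends.

\begin{lemma}\label{escape}
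For every $\e>0$ there is a $C$ with the following property. For any $o$ and $\A$ there is a union $\A'\subset\A$ of at most $C$ arcs such that $|\A\setminus\A'|\le\e|\A|$ and $\pi$ is at most $C$-to-one on $\{\theta\in\A',\ \rho\ge\rho_\A+C\}$.
\end{lemma}

\begin{proof}
We first show that every arc $\A$ contains an arc $\A_1$ with $|\A_1|\ge c|\A|$ such that $\pi$ is injective on $\{\theta\in\A_1,\ \rho\ge\rho_\A+C_1\}$. Here $c$ and $C_1$ depend only on $M$.

In an end, let $r=-\log x$ and let $\vartheta$ be the boundary variable. If $r_1$ is large, $r$ is convex for $r\ge r_1$. So a unit speed geodesic which starts there with $\dot r\ge1/2$ keeps this property, and along it $\vartheta$ varies by $O(e^{-r_1})$. Suppose that $p\in\tilde M$ lies over $\{r\ge r_1\}$, and let $\Sigma_p$ be the sector of rays from $p$ making an angle at most $\pi/3$ with $\nabla r$. Then $\Sigma_p$ projects into a simply connected coordinate rectangle, and hence it projects injectively. Every point of $\tilde M$ is within a fixed distance $D_0$ of such a $p$.

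Let $x_0$ be the point at radius $\rho_\A+T$ on the central ray of $\A$, and choose $p$ as above within $D_0$ of $x_0$. Of the two rays from $p$ at angle $\pi/6$ to $\nabla r$, one makes an angle at least $\pi/6$ with the direction to $o$. Let $B$ be the unit ball centered on this ray at distance $D$ from $p$. By comparison with the plane of curvature $-\kappa^2$, the angles $a,b$ at the ends of a side of length $\ell$ in a geodesic triangle satisfy
\[
\tan(a/2)\tan(b/2)\le e^{-\kappa\ell}.
\]
Fix $D$ large and let $q\in B$. The triangle $opq$ has angle at least $\pi/7$ at $p$, and so it has an acute angle at $q$. If $x$ lies beyond $q$ on the ray from $o$, then $pqx$ has an obtuse angle at $q$, and so it has a small angle at $p$. Therefore $x\in\Sigma_p$.

Now fix $T$ large. Within distance $D_0+D+1$ of $x_0$ we have $\J\approx\J(x_0)\gtrsim e^{\kappa T}/|\A|$. Since $|\nabla\theta|=1/\J$, the arc $\A_1=\theta(B)$ lies in $\A$, and $|\A_1|\gtrsim1/\J(x_0)\gtrsim e^{-CT}|\A|$. This proves the first assertion.

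Apply it again to the two components of $\A\setminus\A_1$, and continue for $m$ generations, where $(1-c)^m\le\e/2$. Fewer than $2^m$ arcs are processed, and we discard those shorter than $\e2^{-m-1}|\A|$. By \eqref{arc} and the exponential growth of $\J$, each remaining arc $\A''$ has $\rho_{\A''}\le\rho_\A+C$. The union of the selected subarcs is the required set.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ext}]
In setting (II) we may take $\phi\in C_0^\infty$, and \eqref{disp} gives the bound $O(S^{-1/4})$. In setting (I) we may assume that $t_n=0$ and consider $t>0$. Lift the frame to $\tilde M$ and take $o=\gamma_n(0)$, $e_1=\dot\gamma_n(0)$. For $b\in C_0^\infty(\R^2)$ put
\[
w_b(t,x)=e^{i\rho^2/4t}A,\qquad A=\frac{1}{2Nt\,\Theta^{1/2}}\;b\Bigl(\frac{X/2t-\xi e_1}{N}\Bigr).
\]
Then $\|w_b(t)\|_2=\|b\|_2$ and $\|w_b(t)\|_4^4\le(2Nt)^{-2}\|b\|_4^4$. Since $\Delta\rho^2=4+2\rho\,\partial_\rho\log\Theta$, the amplitude solves the transport equation, and $(i\partial_t+\Delta)w_b=e^{i\rho^2/4t}\Delta A$. By Lemma~\ref{polar} this has $L^2$ norm $O(1+(Nt)^{-2})$. Thus, on $S/N^2\le t\le|I_n|$,
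\begin{equation}\label{wkb}
\|w_b\|_{L^4}+\|(i\partial_t+\Delta)w_b\|_{L^1L^2}\le C_b\,(S^{-1/4}+|I_n|),
\end{equation}
where $S\ge1$ and $C_b$ depends only on the support and $C^2$ norm of $b$.

We next match $w_b$ with the true solution. Let $\J_0$ be the Jacobi field along $\gamma_n$ with Cauchy data $(0,1)$. In Fermi coordinates, for bounded $x_1$,
\[
X=\Bigl(x_1,\frac{x_1x_2}{\J_0(x_1)}\Bigr)+O(x_2^2),\qquad
\rho^2=x_1^2+\frac{x_1\J_0'(x_1)}{\J_0(x_1)}x_2^2+O(|x_2|^3).
\]
For fixed $s>0$ the support of $w_b(s/N^2)$ has diameter $O(1/N)$. On it $x_1/\J_0\to s/Y_0(s)$ and $\J_0'\to Y_0'(s)$. Hence, in $L^2$,
\[
w_b^\flat(s)\to\mathcal M(s)b:=\frac{1}{2\sqrt{sY_0}}\,e^{\frac i4(y_1^2/s+Y_0'y_2^2/Y_0)}\,b\Bigl(\frac{y_1}{2s},\frac{y_2}{2Y_0}\Bigr).
\]
The operator $\mathcal M(s)$ is unitary. By \eqref{mehler}, $U_k(s,0)\phi=\mathcal M(s)b_s$, where $2\pi i\,b_s$ is the Fourier transform of $e^{\frac i4(y_1^2/s+Y_1y_2^2/Y_0)}\phi$. As $Y_1/Y_0$ is positive and decreasing, $b_s$ converges in $L^2$ to some $b_\infty$.

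Given $\e>0$, choose $b\in C_0^\infty$ with $\|b-b_\infty\|_2\le\e$. If $\lim\xi_n/N_n$ is finite, we also require $b$ to vanish near $-(\lim\xi_n/N_n)e_1$. Put $\Lambda=\xi+N$. For $\zeta\in\operatorname{supp}b$ the vectors $\xi e_1+N\zeta$ have length $\approx\Lambda$, and their directions lie in an arc $\A$ with $|\A|\approx N/\Lambda$. Apply Lemma~\ref{escape} with a sufficiently small parameter, and multiply $b$ by a smooth cutoff of the direction to $\A'$. We obtain functions $b^n$, bounded in $C^2$ uniformly in $n$, with $\|b^n-b\|_2\le\e$.

At each time, $\pi$ has bounded multiplicity on the support of $w_{b^n}$. For $\rho\ge\rho_\A+C$ this is Lemma~\ref{escape}. If the rest of the support is nonempty, then $\Lambda t\lesssim1+\log(\Lambda/N)$, and so its radial width $O(Nt)$ is bounded. Its angular width is bounded by \eqref{arc}. It therefore has bounded diameter, which suffices since the injectivity radius of $M$ is positive.

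Consequently \eqref{wkb} holds, with a constant $C_\e$ independent of $n$ and $S$, for the function $\pi_*w_{b^n}$ on $M$ obtained by summing over fibers. At $t=S/N^2$, Lemma~\ref{approx} shows that this function differs from $e^{it\Delta_g}\phi^\sharp$ by at most $\|b_S-b_\infty\|_2+2\e+o(1)$ in $L^2$. By \eqref{str} and Duhamel's formula, the upper limit in the proposition is at most
\[
C\bigl(\|b_S-b_\infty\|_2+\e\bigr)+C_\e S^{-1/4}.
\]
Now let $S\to\infty$ and then $\e\to0$.
\end{proof}

\noindent{\bf 2.5. Inverse Strichartz estimates.}

We shall require the following concentration lemma, which is proved in \S3.2.

\begin{lemma}\label{conc}
Fix an even $\psi\in C_0^\infty(\R)$, $0<s_0<s_1$ and $\eta>0$. Let $h_n\to0$ and let $f_n$ be bounded in $L^2(M)$. Suppose that
\[
|e^{ih_ns\Delta_g}\psi(h_nP)f_n|\ge\eta h_n^{-1/2}
\]
on a subset of $[s_0,s_1]\times M$ of measure at least $\eta h_n$. Then along a subsequence $f_n^\flat$ has a nonzero weak limit in a frame with $N_n=h_n^{-1/2}$. The same is true for $U_{k_n}(s,0)f_n$, with $h_n=1$, if the $k_n\ge0$ are bounded in $C^\infty$.
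\end{lemma}

\begin{proof}[Proof of Proposition~\ref{inv}]
We start with setting (I) and assume that $I_n\subset[0,1)$. All source terms below vanish for $t\notin I_n$. Take an even $\psi\in C_0^\infty((-2,2))$ equal to one near $[-1,1]$, let $\beta(\tau)=\psi(\tau)-\psi(2\tau)$, and let $\la$ run over the powers of two. Let $\tilde\beta\in C_0^\infty((1/4,4))$ equal one on $[1/2,2]$, and let $B_\la$ be the operator attached to $\tilde\beta$ in (c).

Fix an integer $L\ge2$. Say that $t,t'$ are $\la$-close if $|\lfloor\la t\rfloor-\lfloor\la t'\rfloor|\le L$. For $t\ne t'$ this holds exactly for $\la\le\la(t,t')$, for some dyadic $\la(t,t')$. Inserting $1=\psi(P/\la(t,t'))+\sum_{\la>\la(t,t')}\beta(P/\la)$, we get
\begin{equation}\label{nf}
\langle U^*F,U^*G\rangle=\mathcal N_L(F,G)+\sum_{\la>L}\mathcal F_{\la,L}(F,G),
\end{equation}
where
\begin{align*}
\mathcal N_L(F,G)&=\sum_\la\sum_{J,J'}\langle\psi(P/\la)U^*\one_{J'}F,U^*\one_JG\rangle,\\
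\mathcal F_{\la,L}(F,G)&=\sum_{|j-j'|>L}\langle\beta(P/\la)U^*\one_{J_{j'}}F,U^*\one_{J_j}G\rangle.
\end{align*}
In the first line, $J,J'$ run over the dyadic intervals of length $1/2\la$ with $\la(t,t')=\la$ on $J\times J'$. For these, $L/2\le\la|t-t'|\le L+1$. The identity \eqref{nf} is clear for $F,G\in L^1L^2$, and it extends to $L^{4/3}$ by the bounds below.

\smallskip
\emph{Step 1. If $F_n$ is diffuse and $G_n$ is bounded in $L^{4/3}$, then $\mathcal N_L(F_n,G_n)\to0$.}

By the kernel bound in Lemma~\ref{kernel}, each term is at most $C_Lb_{J'}(F)b_J(G)$, where $b_J(F)=|J|^{-1/4}\|F\|_{L^1(J;L^{4/3})}$. If $\|F\|_{4/3}\le1$, then $\sum_Jb_J(F)^{3/2}\lesssim1$, the sum being over all dyadic intervals. To see this, split $\Phi(t)=\|F(t)\|_{4/3}$ at height $|J|^{-3/4}$. The $\ell^1$ norm of the upper part is at most
\[
\int \Phi\sum_{2^i>\Phi^{-4/3}}2^{-i/4}\,dt\lesssim1.
\]
By H\"older's inequality, the sum of the $3/2$ powers for the lower part is at most
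\[
\int \Phi^{3/2}\sum_{2^i\le \Phi^{-4/3}}2^{i/8}\,dt\lesssim1.
\]
The terms of $\mathcal N_L$ are thus bounded in $\ell^{3/4}$, and it is enough to show that the largest one tends to zero.

Suppose that it does not, and let $J,J'$ and $h=1/\la$ be its parameters. Then $h\to0$, since $|I_n|\to0$. Reversing time if necessary, we may assume that $J$ lies to the right of $J'$. Pick $t_n\in J'\cap I_n$ and let
\[
f_n=\int_{J'}U(t_n,t)F_n(t)\,dt,\qquad u_n(s)=h^{1/2}e^{ihs\Delta_g}\psi(hP)f_n,\qquad t_n+hs\in J .
\]
Use the measures $ds$ and $h^{-1}dx$. Then $\|u_n\|_{L^4}\gtrsim1$ by assumption. Also, $u_n$ is bounded in $L^2$ by unitarity, in $L^\infty_sL^4_x$ by the kernel bound, and in $L^3_sL^6_x$ by \eqref{str}. Interpolating the last two bounds shows that it is bounded in $L^5$. So $|u_n|\gtrsim1$ on a set of measure $\gtrsim1$. Lemma~\ref{conc} gives a frame and a $\phi$ with $\langle f_n,\phi^\sharp\rangle\not\to0$. But by Lemma~\ref{approx},
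\[
\langle f_n,\phi^\sharp\rangle=\bigl\langle F_n,(\one_{J_\infty}U_k(s,0)\phi)^\sharp\bigr\rangle+o(1),
\]
where $J_\infty=\lim h^{-1}(J'-t_n)$. This contradicts the assumption that $F_n$ is diffuse.

\smallskip
\emph{Step 2. Distant intervals interact weakly.} Let $\e_n(L)$ be the supremum of the individual terms of $\mathcal F_{\la,L}(F,G)$, over all $\la$ and all $F,G$ in the unit ball of $L^{4/3}(I_n\times M)$. We claim that
\begin{equation}\label{revival}
\lim_{L\to\infty}\limsup_{n\to\infty}\e_n(L)=0 .
\end{equation}

If not, there are $\la_n\to\infty$, dyadic intervals $J,J'$ of length $1/\la_n$ with $\la_n\operatorname{dist}(J,J')\to\infty$, and bounded $G_n$ supported in $J'\cap I_n$, such that
\[
u_n=U(t,0)\beta(P/\la_n)U^*G_n\quad\text{satisfies}\quad\|u_n\|_{L^4(J\cap I_n)}\gtrsim1.
\]
Put $F_n'=\one_{J\cap I_n}|u_n|^2u_n$. Then
\[
1\lesssim\|\tilde\beta(P/\la_n)U^*F_n'\|_2^2=\langle U^*F_n',U^*B_{\la_n}^2F_n'\rangle+o(1).
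\]
Expand the right side by \eqref{nf} with $L=100$. The terms $\mathcal F_{\la,100}$ vanish for $\la\le64\la_n$, and they are $O(\la^{-\infty})$ for larger $\la$ by (c). By Step 1, $F_n'$ is not diffuse.

So there are a frame and a test function $\varphi$ with $|\langle F_n',\varphi^\sharp\rangle|\gtrsim1$. This forces $N_n^2\gtrsim\la_n$ and $\operatorname{dist}(t_n,J)\lesssim N_n^{-2}$, and hence $N_n^2\operatorname{dist}(t_n,J')\to\infty$. By Lemma~\ref{weak} there is a $\phi$ for which
\[
\langle u_n(t_n),\phi^\sharp\rangle=\langle G_n,\beta(P/\la_n)U(t,t_n)\phi^\sharp\rangle\not\to0 .
\]
Since $\|\beta(P/\la)f\|_4\lesssim\|f\|_4+\la^{-1}\|f\|_2$ by (c), this contradicts Proposition~\ref{ext}.

\smallskip
\emph{Step 3. Summation.} By definition, the form $\mathcal F_{\la,L}$ has norm at most $\e_n(L)$ on $\ell^1L^{4/3}(J_j)$. By Theorem~\ref{cube} and the discrete Christ--Kiselev lemma, it has norm $O(1)$ on $\ell^{3/2}L^{4/3}(J_j)$, uniformly in $L$. By interpolation its norm on $L^{4/3}$ is $O(\e_n(L)^{1/4})$. This is where we need an exponent smaller than $4$ in \eqref{l3}.

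By (c),
\[
\mathcal F_{\la,L}(F_n,F_n)=\mathcal F_{\la,L}(B_\la F_n,B_\la F_n)+O(\la^{-1}).
\]
By \eqref{lp} and Minkowski's inequality, $\sum_\la\|B_\la F_n\|_{4/3}^2\lesssim1$. So \eqref{nf} and Step 1 give
\[
\limsup\|U^*F_n\|_2^2\lesssim\limsup\e_n(L)^{1/4}+L^{-1}.
\]
Letting $L\to\infty$ and using \eqref{revival} finishes the proof in setting (I).

In setting (II) no frequency cutoffs are needed. We have
\[
\|U^*F\|_2^2=\sum\langle U^*\one_{J'}F,U^*\one_JF\rangle,
\]
summed over nonadjacent dyadic intervals of equal length with adjacent parents. By \eqref{disp} each term is $O(e^{-c|J|}b_Jb_{J'})$. If the largest term does not tend to zero, then along a subsequence $|J|$ is constant or tends to zero. In the second case we rescale by $N=|J|^{-1/2}$. The argument of Step 1 then applies, with the second part of Lemma~\ref{conc}.
\end{proof}

\section{Surfaces of bounded geometry}

In this section $M$ is any complete surface of bounded geometry with $K\le-\kappa^2$. We let $\Gamma$ be the group of deck transformations and $d$ the distance on $\tilde M$. We use the rescaled time $s=t/h$. The estimates of Burq, G\'erard and Tzvetkov \cite{BGT} hold under bounded geometry (see \cite{HSTZ}). So, on $M$ and on $\tilde M$, for even $\psi\in C_0^\infty(\R)$,
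\begin{equation}\label{bgt}
\|e^{ihs\Delta}\psi(hP)f\|_{L^4(|s|\le C)}\lesssim h^{-1/4}\|f\|_2 .
\end{equation}
We call an operator \emph{negligible} if it is $O(h^{100})$ from $L^1$ and from $L^2$ into $L^2\cap L^\infty$. We shall need two lemmas, whose proofs we postpone.

\begin{lemma}\label{kernel}
Let $\psi\in C_0^\infty(\R)$ be even and let $s_0>0$. If $c>0$ is small and $s_0\le s\le c\log(1/h)$, then, up to negligible operators, $e^{ihs\Delta}\psi(hP)$ has the kernel
\begin{equation}\label{vv}
T(s,x,y)=h^{-1}e^{id(x,y)^2/4hs}a(s,x,y)
\end{equation}
on $\tilde M$, and the kernel $\sum_{\gamma\in\Gamma}T(s,x,\gamma y)$ on $M$. The amplitude vanishes unless $d(x,y)\le C_\psi s$. For bounded $s$ it is bounded in $C^\infty$, uniformly in $h$. On its support, $|\nabla_x^\ell a|+|\nabla_x^\ell d^2|\le C_\ell e^{C_\ell s}$. If $\psi$ vanishes near $0$, then $|a|\lesssim e^{-c_1s}$ for some $c_1>0$.
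\end{lemma}

\begin{lemma}\label{bil}
Let $T$ have a kernel of the form \eqref{vv}, where $s\in[s_0,s_1]$ and $a$ is bounded in $C^\infty$ and supported in $d(x,y)\le C_0$. There is an $r_0=r_0(M,s_0,s_1,C_0)>0$ with the following property. If $h^{1/2}\le r\le r_0$, and the supports of $f_1,f_2$ lie in a ball of radius $r$ and are at distance at least $r/100$, then
\begin{equation}\label{bile}
\|Tf_1\,Tf_2\|_{L^{5/3}([s_0,s_1]\times\tilde M)}\lesssim h^{-2/5}(r^2/h)^{-1/6}\|f_1\|_2\|f_2\|_2 .
\end{equation}
The same holds for $T=U_k(s,0)$, with $h=1$ and any $r\ge1$, uniformly for $k\ge0$ in a bounded subset of $C^\infty$.
\end{lemma}

\noindent{\bf 3.1. Log-scale Strichartz estimates.}

We now prove Theorem~\ref{log}. Let $h=1/\la$, $\|f\|_2=1$ and $u=Sf=e^{ihs\Delta}\beta(hP)f$. We fix a small $\e>0$, and then take $T_0=c\log\la$ with $c$ much smaller than $\e$. Put
\[
\|u\|_Y^2=\sum_{0\le j\le T_0}\|u\|^2_{L^4(j\le s\le j+1)}.
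\]
By unitarity and time translation it suffices to show that
\begin{equation}\label{goal}
\|u\|_Y^2\lesssim\la^{1/2}.
\end{equation}

On $\tilde M$ this follows from Schur's test. Indeed, by \eqref{bgt} and Lemma~\ref{kernel}, the $(j,j')$ block of $SS^*$ has $L^{4/3}\to L^4$ norm $O(\la^{1/2}e^{-c_1|j-j'|/2})$. On $M$ we split space-time into
\[
A_+=\{|u|\ge\la^{1/2+\e}\},\qquad A_-=\{|u|<\la^{1/2+\e}\}.
\]

\begin{proof}[Proof of \eqref{goal} on $A_+$]
Choose $G$ supported in $A_+$ and of norm one in $\ell^2L^{4/3}$, with $\langle u,G\rangle=\|\one_{A_+}u\|_Y$. By volume comparison, the sum over $\Gamma$ in Lemma~\ref{kernel} has $O(e^{CT_0})$ nonzero terms. So the kernel of $SS^*$ is $O(\la e^{CT_0})$ for $|s-s'|\ge1$. Using \eqref{bgt} for the blocks with $|j-j'|\le1$, we get
\[
\|\one_{A_+}u\|_Y^2\le\|S^*G\|_2^2\lesssim\la^{1/2}+\la e^{CT_0}\|G\|_{L^1}^2 .
\]
Since $\|G\|_{L^1}\le\|\one_{A_+}\|_Y\le\la^{-1/2-\e}\|\one_{A_+}u\|_Y$, the last term can be absorbed.
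\end{proof}

\begin{proof}[Proof of \eqref{goal} on $A_-$]
By \eqref{bgt} we may assume that $s\ge2$. Fix $r_1$ much smaller than the injectivity radius. After splitting $f$ into boundedly many pieces, we may assume that it is supported in a union of sets of diameter at most $r_1$ at mutual distances at least $r_1$. Let $f_\nu$ run over the restrictions of $f\circ\pi$ to all the lifts of these sets, and put $u_\nu=Tf_\nu$.

Up to a negligible error $u\circ\pi=\sum u_\nu$, with $O(e^{CT_0})$ nonzero terms at each point. Separating off the largest term, in the spirit of Bourgain and Guth \cite{BG}, gives
\[
\Bigl|\sum u_\nu\Bigr|\le\max_\nu|u_\nu|+Ce^{CT_0}\max_{\nu\ne\nu'}|u_\nu u_{\nu'}|^{1/2}.
\]
So over $A_-$ we have
\begin{equation}\label{bn}
\Bigl|\sum u_\nu\Bigr|^4\lesssim\sum_\nu|u_\nu|^4+e^{CT_0}\la^{\frac13+\e}\sum_{\nu\ne\nu'}|u_\nu u_{\nu'}|^{5/3}.
\end{equation}
Integrate over a fundamental domain and unfold. By the estimate on $\tilde M$, the first sum contributes to \eqref{goal} at most $\sum_{\nu\bmod\Gamma}\|u_\nu\|^2_{Y}\lesssim\la^{1/2}$. For the second sum we claim that
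\begin{equation}\label{sheets}
\|u_\nu u_{\nu'}\|_{L^{5/3}([2,T_0+1]\times\tilde M)}\lesssim\la^{\frac7{30}+C\e}\|f_\nu\|_2\|f_{\nu'}\|_2,\qquad\nu\ne\nu',
\end{equation}
with an absolute constant $C$. Each $\nu$ interacts with $O(e^{CT_0})$ indices $\nu'$. So \eqref{sheets} bounds the integral of the last term in \eqref{bn} by $\la^{13/18+C\e}$. Its contribution to \eqref{goal} is then $O(T_0\la^{13/36+C\e})$, which is acceptable.

It remains to prove \eqref{sheets}. Let $\delta=\la^{-\e}$. At the cost of a factor $\la^{C\e}$, we may assume that $f_\nu,f_{\nu'}$ are supported in $\delta$-balls about points $y,y'$ with $d(y,y')\ge r_1$, and that $(s,x)$ lies in a $\delta$-ball about a point $(\bar s,\bar x)$. We may also assume that $y,y'$ are within $O(\bar s)$ of $\bar x$.

Fix a small $\sigma>0$ and let $s'=\bar s-\frac32\sigma$. Let $z$ be the position at time $s'$ of the geodesic which leaves $y$ at time $0$ and reaches $\bar x$ at time $\bar s$, and define $z'$ from $y'$ in the same way. The map $\exp_{\bar x}$ does not decrease distances, and on the relevant ball it increases them by at most $e^{CT_0}$. Therefore
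\[
\delta\ll e^{-C'T_0}\le d(z,z')\lesssim\sigma .
\]

Up to a negligible error,
\[
u_\nu(s)=e^{ih(s-s')\Delta}\tilde\beta(hP)u_\nu(s'),
\]
where $\tilde\beta=1$ on $\operatorname{supp}\beta$. By Lemma~\ref{kernel}, the kernel of this composition is an integral in $w$ with phase
\[
\frac1{4h}\Bigl(\frac{d(x,w)^2}{s-s'}+\frac{d(w,y_1)^2}{s'}\Bigr),\qquad y_1\in\operatorname{supp}f_\nu .
\]
Since $K\le0$, the expression in parentheses is uniformly convex in $w$, and its minimum point is within $O(\delta)$ of $z$. So its gradient is $\gtrsim\delta$ outside a ball $B(z,C\delta)$. Integrating by parts a fixed number of times, we may multiply $u_\nu(s')$ by a smooth cutoff to $B(z,2C\delta)$, with an error $O(\la^{-10}\|f_\nu\|_2)$. The same applies to $\nu'$ and $z'$.

Now use Lemma~\ref{bil} with $\sigma h$ in place of $h$, $[s_0,s_1]=[1,2]$, $C_0=1$ and $r=2d(z,z')\ge\delta$. This is allowed if $\sigma$ is small. Since $\frac25-\frac16=\frac7{30}$, we obtain \eqref{sheets}.
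\end{proof}

\noindent{\bf 3.2. Bilinear estimates and concentration.}

We shall use the following case of a theorem of Lee \cite[Theorem 1.1]{Lee}. Let
\begin{equation}\label{phase}
\varphi_0(s,z,\xi)=-\tfrac12z\cdot\xi+\tfrac14A(s)\xi\cdot\xi,\qquad z,\xi\in\R^2,
\end{equation}
where $A'(s)$ is uniformly negative definite. Let $\varphi$ be bounded in $C^\infty$ and sufficiently close to $\varphi_0$ in $C^3$ on a fixed compact set. Let $a_1,a_2$ be amplitudes supported in that set, bounded in $C^\infty$, whose $\xi$-supports are a fixed distance apart. Then for $R\ge1$ the operators $T_ig=\int e^{iR\varphi}a_ig\,d\xi$ satisfy
\begin{equation}\label{lee}
\|T_1g_1\,T_2g_2\|_{L^{5/3}(ds\,dz)}\le C_\e R^{-9/5+\e}\|g_1\|_2\|g_2\|_2 .
\end{equation}
Lee's hypotheses are open conditions, and they hold for $\varphi_0$. Indeed, $\partial^2_{z\xi}\varphi_0=-\frac12I$ and $\partial_s\varphi_0=A'\partial_z\varphi_0\cdot\partial_z\varphi_0$, and his transversality expression is a nonzero multiple of $A'(\xi^1-\xi^2)\cdot(\xi^1-\xi^2)$, where $\xi^i$ lies in the support of $a_i$.

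\begin{proof}[Proof of Lemma~\ref{bil}]
We use a parabolic rescaling, as in \cite{Lee} and \cite{BS1}. In normal coordinates about the center of the ball,
\[
d(x,y)^2=|x|^2-2x\cdot y+H(x,y)y\cdot y
\]
with $H$ smooth. Put $R=r^2/h$, $y=r\xi$ and $x=s(\nu+rz)$, where $\nu\in r\Z^2$, $|\nu|\lesssim1$ and $|z|\le1$. The phase in \eqref{vv} becomes
\[
\frac{|x|^2}{4hs}-\frac{r}{2h}\nu\cdot\xi+R\varphi,\qquad
\varphi=-\tfrac12z\cdot\xi+\frac1{4s}H(s\nu+srz,r\xi)\xi\cdot\xi .
\]
Thus $\varphi=\varphi_0+O(r)$ in $C^\infty$, with $A(s)=H(s\nu,0)/s$.

Let $\J_0,\J_1$ be the Jacobi fields along the geodesic in direction $\nu$ with Cauchy data $(0,1)$ and $(1,0)$. By the formula for the Hessian of the distance, $A(s)$ has the eigenvalue $1/s$ on $\nu$ and the eigenvalue $|\nu|(\J_1/\J_0)(s|\nu|)$ on $\nu^\perp$. Their derivatives are $-s^{-2}$ and $-|\nu|^2/\J_0(s|\nu|)^2$, with the obvious limits at $\nu=0$. So \eqref{lee} applies if $r_0$ is small, after we insert cutoffs to small neighborhoods of the supports of $f_i(r\xi)$.

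To sum over $\nu$, let
\[
g_{i,\nu}=(1-R^{-2}\Delta_\xi)^{-2}\bigl[e^{-ir\nu\cdot\xi/2h}f_i(r\xi)\bigr].
\]
Integrating by parts, we see that on the region indexed by $\nu$ we have $|Tf_i|=h^{-1}r^2|T_ig_{i,\nu}|$, with new amplitudes of the same type. Since $r\nu/2h\in\frac R2\Z^2$, Plancherel's theorem gives $\sum_\nu\|g_{i,\nu}\|_2^2\lesssim r^{-2}\|f_i\|_2^2$. By the triangle and Cauchy--Schwarz inequalities, the constant in \eqref{bile} is at most a multiple of
\[
h^{-2}r^2\cdot r^{6/5}R^{-9/5+\e}=h^{-2/5}R^{-1/5+\e}.
\]

For the kernel \eqref{mehler}, put $x=\operatorname{diag}(s,Y_0(s))(\nu+rz)$ instead. The phase $\varphi$ is then exactly \eqref{phase}, with $A=\operatorname{diag}(1/s,Y_1/Y_0)$. So no upper bound on $r$ or $|\nu|$ is needed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{conc}]
We drop the index $n$ and assume that $\|f\|_2\le1$. Write $\T=h^{1/2}T$ and use the measure $h^{-1}ds\,dx$. Then $\T$ is bounded from $L^2$ to $L^2\cap L^4$.

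Take a uniformly smooth partition of unity $\chi_i$ on $M$, with bounded overlap, subordinate to balls of a fixed radius much smaller than $r_0$ and the injectivity radius. Let $f_i$ be a lift of $\chi_if$. At each point only boundedly many deck translates of the functions $\T f_i$ are nonzero. So the sets $\{|\T f_i|\ge c\eta\}$ have total measure at least $\eta$. The $i$-th set has measure $O(\eta^{-4}\|f_i\|_2^4)$, and $\sum\|f_i\|_2^2\lesssim1$. The indices with small $\|f_i\|_2$ therefore contribute little, and there are boundedly many others. Hence one of these functions, which we call $\tilde f$, satisfies $|\T \tilde f|\gtrsim1$ on a set of measure $\gtrsim1$.

In normal coordinates, let $f_\q=\one_\q \tilde f$, where $\q$ runs over a grid of squares of side $Dh^{1/2}$. As in \cite{TaoVV}, a Whitney decomposition writes $(\T \tilde f)^2$ as a sum over equal or adjacent squares, plus a sum over separated pairs of squares of sides $2^jDh^{1/2}$, $j\ge0$. By \eqref{bile} and the Cauchy--Schwarz inequality, the second sum has $L^{5/3}$ norm $O(D^{-1/3})$. Fix $D$ large. Then $\sum_\q|\T f_\q|^2\gtrsim1$ on a set of measure $\gtrsim1$, and so
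\[
1\lesssim\sum_{\q,\q'}\|\T f_\q\,\T f_{\q'}\|_2^2 .
\]

We have $\|\T f_\q\|_\infty\lesssim D\|f_\q\|_2$. Together with \eqref{bile}, this shows that the pairs at distance at least $\ell h^{1/2}$, where $\ell\gg D$, contribute $O(D^{2/3}\ell^{-5/9})$. Fix $\ell$ large. The remaining pairs contribute at most $C_\ell\sup_\q\|\T f_\q\|_\infty^2$. Thus there are $\q$, $s$ and $x$ with
\begin{equation}\label{corr}
h^{-1/2}\Bigl|\int_\q e^{id(x,y)^2/4hs}a(s,x,y)\chi_i(y)f(y)\,dy\Bigr|\gtrsim1 .
\end{equation}

Let $\gamma$ be the geodesic from the center $y_0$ of $\q$ toward $x$. Take $N=h^{-1/2}$ and $\xi=d(x,y_0)/2hs\lesssim N^2$. In Fermi coordinates along $\gamma$, the sum of $d(x,\cdot)^2/4hs$ and $\xi$ times the first coordinate has a critical point at $y_0$ and Hessian $O(N^2)$. So in this frame, up to a constant phase, \eqref{corr} pairs $f^\flat$ with a function bounded in $C^1$ times the indicator of the rescaled square. Along a subsequence these squares converge to a parallelogram, and the products converge in $L^2$. Therefore $f^\flat$ does not tend weakly to zero.

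For $U_k$ the proof is the same, without the partition of unity. The trajectory of the frame starts at $y_0$, with momentum equal to minus the $y$-gradient of the phase in \eqref{mehler}.
\end{proof}

\noindent{\bf 3.3. Kernel estimates.}

\begin{proof}[Proof of Lemma~\ref{kernel}]
We follow \cite{Be} and \cite[\S3.3]{HSTZ}, keeping track of the phase. Let $m(\tau)=e^{-ihs\tau^2}\psi(h\tau)$ and write
\[
m(P)=\frac1{2\pi}\int\hat m(r)\cos rP\,dr.
\]
By integration by parts, the region $|r|\ge Cs$ contributes a negligible operator. By finite propagation speed, the rest has kernel supported in $d\lesssim s$, and its kernel on $M$ is the sum over $\Gamma$ of its kernel on $\tilde M$.

On $\tilde M$ we insert the Hadamard parametrix. Its coefficients $w_\nu(x,y)$ satisfy $w_0=\Theta^{-1/2}$. By \cite{Be}, each derivative of $w_\nu$ and of $d^2$ grows at most exponentially in $d$. After sufficiently many terms, the remainder has any prescribed number of $r$-derivatives bounded by $Ce^{C|r|}$. It is therefore negligible if $c$ is small. Up to negligible errors, the $\nu$-th term is a constant multiple of
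\[
w_\nu(x,y)\int_{\R^2}e^{id(x,y)\xi_1}\bigl[(\tau^{-1}\partial_\tau)^\nu m\bigr](|\xi|)\,d\xi .
\]
The phase is quadratic. By stationary phase, the integral equals
\[
(hs)^{\nu-1}e^{id^2/4hs}b_\nu(d/2s;h/s)
\]
up to a negligible error. Here $b_\nu$ is smooth, even and supported in $\operatorname{supp}\psi$ in its first argument, and polynomial in its second. This gives \eqref{vv} and the derivative bounds. Also $|a|\lesssim\Theta^{-1/2}+he^{Cs}$. If $\psi$ vanishes near $0$, then $d\gtrsim s$ on the support of $a$, and the last assertion follows from $\Theta\ge\sinh(\kappa d)/\kappa d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{polar}]
The function $w=\partial_\rho\log\J$ solves $\partial_\rho w+w^2=-K$. By comparison $w\ge\kappa$, and $w\lesssim1$ for $\rho\ge1$. The derivative bounds for $\rho\le1$ follow from bounded geometry.

For $\rho\ge1$ we use the orthonormal frame $\partial_\rho$, $E=\J^{-1}\partial_\theta$. Its only nonzero connection coefficients are $\pm w$, and $[\partial_\rho,E]=-wE$. With $f=\log\J$ we find
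\begin{align*}
(\partial_\rho+3w)Ew&=-EK,&(\partial_\rho+4w)E^2w&=-E^2K-3(Ew)^2,\\
(\partial_\rho+w)Ef&=Ew,&(\partial_\rho+2w)E^2f&=E^2w-Ew\,Ef .
\end{align*}
Since $w\ge\kappa$, integrating these equations in turn shows that all four quantities are bounded. So the first two covariant derivatives of $\rho$ and $\log\J$ are bounded. As $\partial_\rho\theta=0$ and $E\theta=1/\J$, those of $\theta$ are $O(1/\J)$. Finally, $X=\rho(\cos\theta,\sin\theta)$ and $\rho\le\J$.
\end{proof}

\section{Local compactness}

It remains to prove Lemma~\ref{weak}. We use a local form of Doi's commutator argument \cite{Doi}.

\begin{proof}[Proof of Lemma~\ref{weak}]
Let $v_n=u_n^\flat$. We may assume that the intervals $N_n^2(I_n-t_n)$ converge to an interval $I_\infty$. We may also assume that $I_\infty$ is not a point, since otherwise H\"older's inequality gives the result. On compact sets $(i\partial_s+H_n)v_n=\mu|v_n|^2v_n$ for large $n$, and so the $v_n$ are equicontinuous in $H^{-2}_{loc}$. Along a subsequence, $v_n(s)\rightharpoonup v(s)$ in $L^2$ for each $s$ in the interior of $I_\infty$. The limit lies in $L^\infty L^2\cap L^4$ and is weakly continuous, with $v(0)=0$.

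We claim that $v_n\to v$ in $L^2_{loc}$. Let $J$ be a compact interval in the interior of $I_\infty$ and let $\chi_0\in C_0^\infty(\R^2)$ be real. Let $\chi\in C_0^\infty(\R^2)$ be real and equal to one near $0$, and put $p_R(\eta)=1-\chi(\eta/R)$. For fixed $R$, $\chi(D/R)\chi_0v_n$ converges strongly. So it suffices to show that
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{n\to\infty}\|p_R(D)\chi_0v_n\|_{L^2(J\times\R^2)}=0 .
\end{equation}

For large $L$, let $B$ be an operator with compactly supported kernel and symbol
\[
b(y,\eta)=\chi(y/L)\,\frac{p_R(\eta)^2}{2|\eta|}\int_{-\infty}^0\chi_0^2\Bigl(y+r\frac\eta{|\eta|}\Bigr)dr .
\]
For fixed $L$ this symbol is bounded in $S^{-1}$ and supported where $|\eta|\gtrsim R$. Thus $B$ and $B^*$ are $O_L(R^{-1/2})$ from $L^2$ to $H^{1/2}\subset L^4$. Also,
\[
2\eta\cdot\nabla_yb=\chi_0^2p_R^2+O(1/L).
\]
The last term is a symbol of order zero supported where $|\eta|\gtrsim R$, so the corresponding operator has norm at most $C/L+C_LR^{-1/2}$.

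The principal symbol of $H_n$ is real. So \eqref{conv} implies that
\[
BH_n-H_n^*B\to[B,\Delta+ky_2^2]
\]
in operator norm on $L^2$. Now integrate the derivative of $\langle Bv_n,v_n\rangle$ over $J$. This is justified by inserting a factor $\chi(\eta/R')$ in $b$ and letting $R'\to\infty$. The boundary terms, the nonlinear terms and the lower order terms are all $O_L(R^{-1/2})$. We obtain
\[
\limsup_{n\to\infty}\|p_R(D)\chi_0v_n\|^2_{L^2(J\times\R^2)}\le C/L+C_LR^{-1/2}.
\]
Here $C$ is independent of $L$, because the $v_n(s)$ are bounded in $L^2(\R^2)$. This proves \eqref{tight}.

By interpolation, $v_n\to v$ in $L^q_{loc}$ for $q<4$. Hence $v$ solves the limit equation in the sense of distributions. Testing against Schwartz solutions of the linear equation shows that it satisfies Duhamel's formula with zero data. By uniqueness, $v=0$.
\end{proof}

\end{document}
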